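\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\MM}{\mathcal M}
\newcommand{\BM}{\overline{\mathcal M}}
\newcommand{\BB}{\overline{\mathcal B}}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\oY}{\overline Y}
\newcommand{\sN}{\mathsf N}
\newcommand{\sK}{\mathsf K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Extremality of loci of bielliptic curves]{Extremality of loci of bielliptic curves\\ in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Double covers of elliptic curves form a locus of codimension $g-1$ in the moduli space of curves of genus $g$. We prove that, for all sufficiently large $g$, its closure is the only effective cycle in its numerical class. The same holds after marking any number of ramification points. These loci therefore span non-tautological extremal rays of the cones of effective classes. The main step is the construction, from the Ceresa cycle, of a nef class that detects bielliptic curves.
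\end{abstract}

\maketitle

A smooth curve is {\it bielliptic} if it is a double cover of a curve of genus one. In genus $g\geq 6$ the cover is unique, and it has $2g-2$ ramification points. For $0\leq n\leq 2g-2$, the bielliptic curves with $n$ marked ramification points form an irreducible locus $\mathcal B_{g,n}\subset\MM_{g,n}$ of dimension $2g-2$. We study the position of its closure in the cone of effective classes of $\BM_{g,n}$. The main case is that of $\BB_g:=\BB_{g,0}$.

For double covers of the line, Chen and Coskun proved extremality in $\BM_{3,1}$ and $\BM_4$ (\cite{CC}). Chen and Tarasca treated genus two with any number of marked Weierstrass points (\cite{CT}), and Blankers allowed conjugate pairs and free points as well (\cite{Bl}); see \cite{Ch} for a survey. The recursion in \cite{CT} takes place in the cone of effective tautological classes, which is the whole effective cone for the spaces of genus two treated there. Bielliptic loci are the standard examples of cycles outside the tautological ring (\cite{GP}, \cite{vZ}). We show that they are extremal too.

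\begin{thm}
\label{main}
There is an integer $g_0$ with the following property. For $g\geq g_0$ and $0\leq n\leq 2g-2$, the only effective cycle with real coefficients on $\BM_{g,n}$ numerically equivalent to $\BB_{g,n}$ is $\BB_{g,n}$ itself. In particular, $[\BB_{g,n}]$ is rigid and extremal in the cone of effective classes of codimension $g-1+n$. The ray that it spans contains no nonzero tautological class.
\end{thm}

The proof uses no formula for $[\BB_g]$. It rests instead on an inequality valid for all subvarieties of $\BM_g$ of large enough dimension. The Ceresa cycle has a class $k$ of degree one with coefficients in $\Lambda^3H^1$, defined over the locus $\MM_g^{ct}$ of curves of compact type. Contracting copies of $k$ along a trivalent graph gives an algebraic class on $\MM_g^{ct}$, as in the work of Kawazumi and Morita (\cite{KM}). Let $m$, $\sN$, $\sK$ be the classes given by the theta graph, the square with two opposite sides doubled, and the tetrahedron; the signs are fixed in \S\ref{ceresa}. The class $m$ is a positive multiple of the Moriwaki divisor class (\cite{HR}). Since $\lambda_g$ vanishes on the complement of $\MM_g^{ct}$, the product
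\[
\Psi_s:=\lambda_g\, m^{s-2}\,\Phi,\qquad\text{where}\qquad \Phi:=m^2+18\,\sN-24\,\sK,
\]
is a well-defined class of codimension $g+s$ on $\BM_g$.

\begin{thm}
\label{nef}
There is an integer $s_0$, independent of $g$, such that $\Psi_s$ is nef for all $s\geq s_0$. Assume moreover that $g\geq s+3$, and let $h$ be an ample class. Let $X\subset\BM_g$ be a subvariety of dimension at least $2g-2$ whose general element is smooth and not hyperelliptic. Then
\[
\Psi_s\cdot h^{\dim X-g-s}\cdot[X]=0\qquad\text{if and only if}\qquad X=\BB_g.
\]
\end{thm}

Our argument is asymptotic, and we do not compute $s_0$ or $g_0$.

\vskip4pt

\noindent{\bf Structure of the paper.} We recall the properties of $k$ in \S\ref{ceresa}, and prove a Hodge index theorem for integrals against $\lambda_g$ in \S\ref{pos}. The two are combined in \S\ref{ineq} to show that $\Psi_s$ is nef. The idea is that a graph with four vertices can be cut into halves in several ways, and the index theorem gives opposite signs for different cuts. In \S\ref{equality} we study the case of equality and complete the proof of Theorem \ref{nef}. Boundary and hyperelliptic cycles are separated from $\BB_g$ by a test cycle in \S\ref{test}. Theorem \ref{main} is proved in \S\ref{loci}.

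\vskip4pt

\noindent{\bf Notation.} We work over $\mathbb C$. Subvarieties are irreducible, and cohomology has real coefficients. A class is {\it nef} if it has non-negative degree on every subvariety of complementary dimension. We denote by $\EE$ the Hodge bundle, by $\lambda_g$ its top Chern class, and by $\Delta_{\rm irr}$ the complement of $\MM_g^{ct}$ in $\BM_g$. We represent the ample class $h$ by a multiple of a Fubini--Study form.

\section{On the Ceresa class}
\label{ceresa}

\subsection{Coefficients}
Let $\HH$ be the variation of Hodge structure with fibre $H^1(C,\mathbb R)$ on $\MM_g^{ct}$, or its pull-back to a smooth variety $Y$. We identify $\HH$ with its dual by the intersection form $\omega$. A real class in $H^p(Y,\HH^{\otimes q})$ is a {\it Hodge class} if it lies in $W_{p+q}\cap F^{(p+q)/2}$. Hodge classes are preserved by products, contractions and pull-backs. Those of degree $p=0$ are called {\it Hodge tensors}.

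We place $\HH$ in odd degree and use the Koszul sign rule throughout. Thus $\omega$, and more generally any class with coefficients in $\Lambda^q\HH$, is {\it symmetric} in its indices. We write $\la\alpha,\beta\ra$ for the contraction of all indices of $\alpha$ with those of $\beta$. With this convention $\la\omega,\omega\ra=-2g$, and a Hodge tensor $\beta$ with $q$ indices satisfies
\[
\la\beta,\beta\ra=(-1)^{q/2}|\beta|^2,
\]
where $|\cdot|$ is the Hodge norm. For an endomorphism this is the Hilbert--Schmidt norm.

\subsection{The form \texorpdfstring{$k$}{k}}
The map $j(x)=(2g-2)x-K_C$ from the universal curve to the universal Jacobian extends over $\MM_g^{ct}$. A flat local section $\gamma$ of $\HH$ defines a closed one-form on the universal Jacobian, with constant coefficients in the flat real coordinates. Let $\tilde\gamma$ be its pull-back by $j$, divided by $2g-2$. This form restricts to the harmonic representative of $\gamma$ on each curve. It has type $(1,0)$ along any curve on which $\gamma$ is holomorphic. Integration over the fibres defines a closed one-form with values in $\Lambda^3\HH$:
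\begin{equation}
\label{defk}
k(\gamma_1,\gamma_2,\gamma_3):=\int_C\tilde\gamma_1\wedge\tilde\gamma_2\wedge\tilde\gamma_3 .
\end{equation}
By Stokes' theorem, $k$ is a constant multiple of the derivative, in flat coordinates, of the normal function of the Ceresa cycle $j_*C-(-j)_*C$. This normal function is defined on all of $\MM_g^{ct}$ (see \cite{Ha}). Hence $k$ is smooth there, and \eqref{defk} holds along each boundary stratum. The class of $k$ is, up to a constant, a Leray component of the class of the image of $j$. It is therefore algebraic, and so are its contractions along graphs. It is traceless, since $H^1(\MM_g,\HH)=0$.

For a tangent vector $\xi$ of type $(1,0)$, formula \eqref{defk} shows that $k_\xi$ has a single Hodge type: it pairs only with two holomorphic classes and one antiholomorphic class. So the $(1,1)$-form
\[
m:=\la k,k\ra
\]
is semidefinite, with kernel $\{\xi : k_\xi=0\}$. We choose the sign of the contraction so that $m\geq0$. If $S$ is an endomorphism of the variation $\HH^{\otimes3}$ on $Y$, then in the same way $\la Sk,Sk\ra$ lies between $0$ and a multiple of $m$.

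\subsection{Contractions}
Let $u,u'\in H^1(Y,\HH^{\otimes3})$, each with a {\it distinguished index}, which we write last. Repeated indices being contracted, set
\[
T(u,u')_{12|34}:=u_{12e}\,u'_{34e},\qquad \Omega(u,u')_{12}:=u_{ef1}\,u'_{ef2}.
\]
We abbreviate $T(u):=T(u,u)$ and $T:=T(k)$, and similarly for $\Omega$. Let $\alpha^\times$ denote $\alpha$ with its second and fourth indices exchanged. The classes in the introduction are
\[
\sN:=\la\Omega,\Omega\ra,\qquad \sK:=\la T,T^\times\ra .
\]
Cutting the square with two doubled sides in the two possible ways gives
\begin{equation}
\label{cross}
\begin{aligned}
\la T(u,u'),T(u,u')\ra&=\la\Omega(u),\Omega(u')\ra,\\
\la\Omega(u,u'),\Omega(u,u')\ra&=\la T(u),T(u')\ra .
\end{aligned}
\end{equation}

We will need the IH relation (\cite{KM}; see also \cite{RW}), in the following form: {\it the class}
\begin{equation}
\label{IH}
\widetilde T:=T+\omega\otimes F+F\otimes\omega,\qquad F:=-\frac1{2g+2}\Big(\Omega+\frac{m}{4g+2}\,\omega\Big),
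\end{equation}
{\it is symmetric in all four indices after restriction to $\MM_g$.}
Here is the proof. Contracting the forms $\tilde\gamma$ on the two factors of the fibre square of the universal curve gives the Poincar\'e class. This is the class of the diagonal, corrected by the pull-backs of one class from each factor. Hence $T=\Sigma-\omega\otimes F-F\otimes\omega$ on $\MM_g$, for some symmetric $\Sigma$ and $F$. The contractions of $T$ in the indices $(1,2)$ and $(1,3)$ are $0$ and $\Omega$. Subtracting them gives $\Omega=-(2g+2)F+\la F,\omega\ra\omega$, and this determines $F$.

\section{Positivity on the locus of compact type}
\label{pos}

By a {\it family} we mean a map $\oY\to\BM_g$ from a smooth projective variety such that the preimage $D$ of $\Delta_{\rm irr}$ is a divisor with simple normal crossings, possibly empty. We set $Y:=\oY\setminus D$. Every subvariety not contained in $\Delta_{\rm irr}$ is the image of a generically finite family.

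The class $\lambda_g$ vanishes on each component of $D$, hence on $D$ by \cite[8.2.7]{De}. It therefore lifts to $H^{2g}_c(Y)$. A Hodge class $\beta\in H^*(Y)$ extends to $\oY$. The number $\int\lambda_g\beta$ can be computed either with the lift or with the extension, and so it depends on neither. It is also unchanged by modifications of $\oY$ along $D$.

\subsection{Semipositive classes}
A tangent vector $\xi$ of $Y$ acts by the derivative of the period map, $v\mapsto\xi v$, from $H^{1,0}$ to $H^{0,1}$. Call $v\in H^{1,0}$ {\it regular} if $\xi\mapsto\xi v$ is surjective, and let $T_v$ be the kernel of this map. Let $\Theta_v$ be the pull-back of the volume form of $H^{0,1}$ by this map. The curvature of $\EE$ is the product of the period derivative with its adjoint. Expanding the determinant, one finds that the top Chern form $\Theta$ of $\EE$ is a positive multiple of the average of $\Theta_v$ over unit vectors $v$. The form $\Theta$ is integrable, and defines a closed positive current of class $\lambda_g$ on $\oY$ (\cite{Mu}, \cite[\S5]{CKS1}). Its positivity was used for compact families by Keel and Sadun (\cite{KS}).

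We call a smooth closed $(1,1)$-form on $Y$, or its class, {\it semipositive} if it is non-negative and has finite mass near $D$. The form $m$ is a multiple of the curvature of the biextension metric of an admissible normal function paired with itself (\cite{HR}, \cite{Ha}). Local potentials of such a metric extend to plurisubharmonic functions across $D$, after adding multiples of the logarithms of the equations of $D$ (\cite[\S1.2]{BP}). Hence $m$ and all the forms $\la Sk,Sk\ra$ are semipositive.

\begin{lem}
\label{semi}
{\rm(i)} Let $\alpha_1,\dots,\alpha_N$ be semipositive, with $N=\dim Y-g$. Then $\int\lambda_g\alpha_1\cdots\alpha_N\geq0$. The inequality is strict if $\alpha_1\wedge\dots\wedge\alpha_N$ is nonzero on $T_v$ for some regular $v$.

{\rm(ii)} An algebraic semipositive class is a limit in $H^2(Y)$ of restrictions of ample $\mathbb Q$-divisors on modifications of $\oY$ along $D$.

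{\rm(iii)} If $\lambda_g\neq0$ in $H^*(\oY)$, then the orthogonal projectors onto any two real subvariations of $\HH$ commute.
\end{lem}

\begin{proof}
By the Skoda--El Mir theorem, each $\alpha_i$ extends to a closed positive current on $\oY$. Let $A$ be a K\"ahler form in an ample class. Demailly's regularization (\cite[Theorem 3.2]{DP}) gives positive currents of class $\alpha_i+\epsilon_lA$, with $\epsilon_l\to0$, whose potentials have analytic singularities and decrease to that of $\alpha_i$. Their poles lie in $D$. On a modification of $\oY$ along $D$, each of them is the sum of a divisor over $D$ and a positive current $\alpha_{i,l}$ with locally bounded potentials. The class of $\alpha_{i,l}$ is nef, which gives (ii).

The number $\int\lambda_g\prod_i(\alpha_i+\epsilon_lA)$ is the total mass of the positive measure $\Theta\wedge\bigwedge_i\alpha_{i,l}$. On $Y$ these measures converge weakly to $\Theta\wedge\bigwedge_i\alpha_i$, by the Bedford--Taylor theorem. Therefore $\int\lambda_g\prod_i\alpha_i\geq\int_Y\Theta\wedge\bigwedge_i\alpha_i$, and (i) follows.

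For (iii), the commutator $e$ of the two projectors is an endomorphism of the variation $\HH$, skew-adjoint for $\omega$. Since $\omega(\xi v,v')$ is symmetric in $v$ and $v'$, we get $\omega(\xi v,ev)=0$ for all $\xi$ and $v$. If $e\neq0$, then no $v$ is regular, and so $\Theta=0$.
\end{proof}

\subsection{An index theorem}
\label{indexS}
Write $\dim Y=g+r+s$ with $s\geq2$. Let $L$ be an algebraic semipositive class with $V:=\int\lambda_gh^rL^s>0$. For Hodge classes $\alpha,\alpha'\in H^2(Y,\HH^{\otimes q})$, with $q$ even, set
\[
(\alpha,\alpha'):=\frac1V\int\lambda_gh^rL^{s-2}\la\alpha,\alpha'\ra .
\]
The {\it flat part} of $\alpha$ is the Hodge tensor $\bar\alpha$ such that $(\alpha,L\beta)=\la\bar\alpha,\beta\ra$ for all Hodge tensors $\beta$. Taking flat parts commutes with morphisms of variations, in particular with contractions. Let $\alpha_0:=\alpha-L\bar\alpha$.

\begin{lem}
\label{index}
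One has $(-1)^{q/2}(\alpha_0,\alpha_0)\leq0$.
\end{lem}

\begin{proof}
We adapt the argument of Bloch and Gieseker (\cite{BG}; see also \cite{RT}). The inequality is continuous in the classes $L,h\in H^2(Y)$. By Lemma \ref{semi}(ii) we may replace both by ample classes on $\oY$. General hyperplane sections have the same monodromy group, so we may also assume that $r=0$ and $s=2$.

Let $I^p$ be the intersection cohomology of $\oY$ in degree $p$ with coefficients in $\HH^{\otimes q}$. It surjects onto the lowest weight part of $H^p(Y,\HH^{\otimes q})$ (\cite{PS}), so $\alpha$ lifts to a Hodge class in $I^2$. Intersection cohomology satisfies the hard Lefschetz theorem and the Hodge--Riemann relations for every K\"ahler class (\cite{CKS2}, \cite{KK}). For real $t\geq0$, let $c_i(t)$ be the Chern classes of $\EE$ formally twisted by $tL$. On the Hodge classes in $I^2$ consider the form
\[
Q_t(\alpha,\alpha'):=(-1)^{q/2}\int c_g(t)\la\alpha,\alpha'\ra .
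\]

We claim that $Q_t$ is nondegenerate for $t>0$. Since $\EE$ is nef, $z:=c_1(\mathcal O(1))+tL$ is a K\"ahler class on $\mathbb P(\EE)$, which has dimension $2g+1$. If $c_g(t)\alpha=0$, then $z$ annihilates the class $(z^{g-1}-c_1(t)z^{g-2}+\dots\pm c_{g-1}(t))\,\alpha$ of degree $2g$. By hard Lefschetz this class is zero, hence $\alpha=0$.

The signature of $Q_t$ is thus constant for $t>0$. As $t\to\infty$ we have $t^{-g}c_g(t)\to L^g$. By the Hodge--Riemann relations, the positive index of $Q_t$ equals the dimension of the space of Hodge tensors. The positive index of $Q_0$ is at most this number. Now $Q_0$ is positive definite on the classes $L\beta$, with $\beta$ a Hodge tensor, so it is non-positive on their orthogonal complement. Finally $Q_0=(-1)^{q/2}V(\cdot,\cdot)$, because $\lambda_g$ lifts to $H_c^{2g}(Y)$.
\end{proof}

It follows that $\|\alpha\|^2:=|\bar\alpha|^2+|(\alpha_0,\alpha_0)|$ defines a seminorm. It is invariant under permutations of the indices, and $|(\alpha,\alpha')|\leq\|\alpha\|\,\|\alpha'\|$. Moreover,
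\begin{equation}
\label{signs}
\begin{aligned}
(\alpha,\alpha)&=\|\alpha\|^2-2|\bar\alpha|^2\geq-|\bar\alpha|^2 &&\text{if } q=2,\\
(\alpha,\alpha)&=2|\bar\alpha|^2-\|\alpha\|^2 &&\text{if } q=4.
\end{aligned}
\end{equation}

\section{A nef class}
\label{ineq}

\subsection{Splittings of the Hodge structure}
Let $\HH=U\oplus W$ be an orthogonal decomposition of real variations of Hodge structure on $Y$. We name the components of $k$ as follows:
\[
a:=k_{UWW},\qquad b:=k_{UUW},\qquad c:=k_{WWW},\qquad d:=k_{UUU}.
\]
Let $k^\perp$ be the projection of $k$ to the orthogonal complement of $U\wedge\Lambda^2W$. It consists of $b$, $c$ and $d$. We write $a_U$ or $a_W$ according to whether the distinguished index of $a$ is in $U$ or in $W$, and likewise for $b$. Then
\begin{equation}
\label{blocks}
\begin{aligned}
\Omega_{UU}&=\Omega(a_U)+2\,\Omega(b_U)+\Omega(d),\\
\Omega_{WW}&=2\,\Omega(a_W)+\Omega(b_W)+\Omega(c),\\
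\Omega_{UW}&=\Omega(a_U,c)+2\,\Omega(b_U,a_W)+\Omega(d,b_W),\\
T_{UW|UW}&=T(b_U)+T(a_W),\\
T_{WW|UW}&=T(a_U,b_U)+T(c,a_W).
\end{aligned}
\end{equation}
Write $\alpha\equiv0$ if $\int\lambda_g\la\alpha,\beta\ra=0$ for every Hodge class $\beta$ of complementary degree.

\begin{lem}
\label{rel}
{\rm(i)} The relation $\alpha\equiv\alpha^\times$ holds for
\[
\alpha=T_{UW|UW}\qquad\text{and for}\qquad \alpha=T_{WW|UW}-\tfrac1{2g+2}\,\omega_W\otimes\Omega_{UW}.
\]

{\rm(ii)} If $\rk U=2$, then $\la\Omega(a_W),\Omega(a_W)\ra\equiv0$ and $\la T(a_W),T(a_W)^\times\ra\equiv0$.

{\rm(iii)} If $\rk U=2$ and $k^\perp=0$, then $\Phi\equiv0$.
\end{lem}

\begin{proof}
The two classes in (i) are components of the class $\widetilde T$ of \eqref{IH}. The difference $\widetilde T-\widetilde T^\times$ vanishes on $\MM_g$. On $\MM_g^{ct}$ it is therefore a sum of push-forwards of flat tensors $\beta_i-\beta_i^\times$ from the spaces $\MM_{i,1}^{ct}\times\MM^{ct}_{g-i,1}$. By symplectic invariant theory, $\beta_i$ is a combination of tensors obtained by permuting the indices of $\omega'\otimes\omega''$, where each of $\omega',\omega''$ is the intersection form of one side of the node.

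Pull back to $Y$ by the refined Gysin map. The pairing with a Hodge class becomes a combination of integrals against $\lambda_g$ over families $Y'$ that map properly to $Y$ and carry a distinguished separating node. A family with $\lambda_g=0$ contributes nothing. On any other family, $\omega'$ and $\omega''$ have no component in $U\otimes W$, by Lemma \ref{semi}(iii). Then the $WW|UW$ component of $\beta_i$ is zero, and its $UW|UW$ component is symmetric in the two $W$ indices. This proves (i).

Let $\rk U=2$. Then $b$ is the product of $\omega_U$ with a class in $H^1(Y,W)$, so $T(b_U)=T(b_U)^\times$. By (i) and \eqref{blocks}, we have $T(a_W)\equiv T(a_W)^\times\equiv\Sigma$, where $\Sigma$ is their average. The class $\Sigma$ is symmetric in its $W$ indices, hence also in its $U$ indices. It is thus a multiple of $\omega_U$, and contracting gives $\Sigma=-\frac12\,\omega_U\otimes\Omega(a_W)$. By \eqref{cross},
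\[
\la\Omega(a_W),\Omega(a_W)\ra=\la T(a_W),T(a_W)\ra\equiv\la\Sigma,\Sigma\ra=-\tfrac12\la\Omega(a_W),\Omega(a_W)\ra ,
\]
and (ii) follows.

In case (iii), $\Omega_{UU}$ is a multiple of $\omega_U$ with contraction $m/3$, so it equals $-\frac m6\,\omega_U$. Hence $\sN\equiv-m^2/18$ by (ii). To compute $\sK$, label each edge of the tetrahedron by $U$ or $W$. Only the three labellings in which the $U$ edges form a perfect matching contribute. Each gives $\la T(a_W),T(a_W)^\times\ra$, so $\sK\equiv0$.
\end{proof}

\subsection{Estimates for contractions}
We keep the setting of \S\ref{indexS}. Up to sign, the flat part of $k\otimes k$ is the self-adjoint endomorphism $R$ of the variation $\HH^{\otimes3}$ such that
\[
\tr(SR)=\frac1V\int\lambda_gh^rL^{s-1}\la Sk,k\ra
\]
for every endomorphism $S$ of that variation. Here and below, traces, adjoints and inequalities of operators refer to the Hodge metric on any one fibre. By Lemma \ref{semi}(i), $\tr(SRS^*)\geq0$ for all $S$. Taking for $S$ a spectral projector of $R$ shows that $R\geq0$.

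For $u=Sk$, set $R_u:=SRS^*$ and $\wt(u):=\tr R_u$. Given a distinguished index, let $\rho_u$ be the partial trace of $R_u$ over the other two indices, and let $\mu_u$ be the partial trace over the distinguished one. These are non-negative operators on $\HH$ and on $\HH^{\otimes2}$. Up to sign, they are the flat parts of $\Omega(u)$ and of $T(u)$. Set
\[
\nu(u):=|\rho_u|+|\mu_u|\leq2\wt(u).
\]

\begin{lem}
\label{est}
For $u=Sk$ and $u'=S'k$, both $\|T(u,u')\|^2$ and $\|\Omega(u,u')\|^2$ are at most $4\,\nu(u)\,\nu(u')$.
\end{lem}

\begin{proof}
By \eqref{cross} and \eqref{signs},
\[
\|\Omega(u)\|^2+\|T(u)\|^2=2|\rho_u|^2+2|\mu_u|^2\leq2\,\nu(u)^2 .
\]
The flat part of $T(u,u')$ is, up to sign, a partial trace of $SRS'^*$. It is thus the off-diagonal block of a non-negative operator with diagonal blocks $\mu_u$ and $\mu_{u'}$, and its squared norm is at most $|\mu_u|\,|\mu_{u'}|$. Using \eqref{cross} and \eqref{signs} again,
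\[
\|T(u,u')\|^2\leq2\,|\mu_u|\,|\mu_{u'}|+\|\Omega(u)\|\,\|\Omega(u')\|\leq4\,\nu(u)\,\nu(u').
\]
The proof for $\Omega(u,u')$ is the same.
\end{proof}

For a Hodge class $\alpha\in H^4(Y)$, write $\{\alpha\}:=\frac1V\int\lambda_gh^rL^{s-2}\alpha$. Suppose that $\alpha$ is the contraction of $u_1,\dots,u_4$ along a tetrahedron. Any pair of opposite edges distinguishes one index at each vertex, and cuts the graph into two classes of the form $T(u_i,u_l)$. For each of the three such pairs, Lemma \ref{est} gives
\begin{equation}
\label{tetra}
\{\alpha\}^2\leq16\,\nu(u_1)\,\nu(u_2)\,\nu(u_3)\,\nu(u_4).
\end{equation}
In particular, the distinguished index at one given vertex may be chosen freely.

\subsection{The inequality}

\begin{prop}
\label{key}
There is an integer $s_0$ such that, for every $g$ and every family of dimension $g+r+s$ with $r\geq0$ and $s\geq s_0$,
\[
\int\lambda_gh^rm^{s-2}\,\Phi\geq0 .
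\]
If equality holds and $\int\lambda_gh^rm^s>0$, then there is a real subvariation $U\subset\HH$ of rank two such that $\int\lambda_gh^rm^{s-1}\la k^\perp,k^\perp\ra=0$.
\end{prop}

\begin{proof}
Suppose first that $\int\lambda_gh^rm^s=0$, and let $A$ be ample on $\oY$. If $\int\lambda_gh^rA^s=0$, then the positive current $\Theta\wedge h^r$ is zero, and all the integrals vanish. Otherwise take $L=m+\epsilon A$. Then $\wt(k)\leq1$, so $\{\Phi\}$ is bounded independently of $\epsilon$ by Lemma \ref{est}. Since $V\to0$ as $\epsilon\to0$, the integral in the statement is zero.

From now on we take $L=m$. Thus $\wt(k)=1$ and
\[
\{\Phi\}=1+18\{\sN\}-24\{\sK\}.
\]
If the proposition fails, there is a sequence of counterexamples with $s\to\infty$, and hence $g\to\infty$. All of them have $\{\Phi\}\leq0$. Limits below refer to this sequence. Let $\rho:=\rho_k$, an operator on $\HH$ of trace one.

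\vskip4pt
\noindent{\it Step 1: a bound for $\sN$.}
Suppose that in each family we are given a splitting $\HH=U\oplus W$ and a number $\delta$ such that
\begin{equation}
\label{hyp}
\rho(U)\subset U,\qquad \rho|_W\leq\delta,\qquad(1+\rk U)\,\delta\to0 .
\end{equation}
Set $x:=\wt(k^\perp)=1-3\wt(a)$. The numbers $\nu(b)$, $\nu(c)$, $\nu(d)$ are at most $2x$, for any distinguished index. We claim that
\begin{equation}
\label{small}
\nu(a_W)\to0 .
\end{equation}
Indeed, $\rho_{a_W}\leq\rho|_W\leq\delta$. The operator $\mu_{a_W}$ acts on $U\otimes W$, and its partial trace over $U$ is at most $\delta$. Since an element of $U\otimes W$ has rank at most $\rk U$, it follows that $\mu_{a_W}\leq\delta\rk U$. Both operators have trace at most one, whence \eqref{small}.

Let $P:=T(a_U,b_U)$. By Lemma \ref{est}, \eqref{blocks} and \eqref{small},
\[
\|P\|=O(\sqrt x),\qquad\|T(c,a_W)\|=o(1)\sqrt x,\qquad\|\omega_W\otimes\Omega_{UW}\|=O(\sqrt{gx}).
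\]
Pairing the second relation of Lemma \ref{rel}(i) with $P$ therefore gives $(P,P)=(P,P^\times)+o(1)x$. Now $(P,P^\times)$ is the value of a tetrahedron with vertices $a,a,b,b$. It is $o(1)x$ by \eqref{tetra} and \eqref{small}. By \eqref{cross} we conclude that
\[
(\Omega(a_U),\Omega(b_U))=(P,P)=o(1)x .
\]
The flat part of $\Omega_{UW}$ is zero, because $\rho$ preserves $U$. So $(\Omega_{UW},\Omega_{UW})\geq0$ by \eqref{signs}. Set
\[
y:=(\Omega(b_U),\Omega(b_U))=(T(b_U),T(b_U)).
\]
Expanding $\Omega_{UU}$ by \eqref{blocks} and applying \eqref{signs} to $\Omega(a_U)$, we obtain
\begin{equation}
\label{Nbound}
\{\sN\}\geq-|\rho_{a_U}|^2+4y+(\Omega_{WW},\Omega_{WW})-o(1)x-O(\wt(d)).
\end{equation}

\vskip4pt
\noindent{\it Step 2: a first splitting.}
Let $N(\delta)$ be the number of eigenvalues of $\rho$ greater than $\delta$. Since $\int_0^1N(\delta)\,d\delta=1$, there is $\delta\in[s^{-1/4},s^{-1/8}]$ with $\delta N(\delta)\leq8/\log s$. Let $U$ be the sum of the eigenspaces with eigenvalue greater than $\delta$. Then \eqref{hyp} holds, and $\rk U\leq s^{1/4}$.

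We show that $\wt(d)\to0$. Both $m_d:=\la d,d\ra$ and $m':=m-m_d$ are semipositive, and $m_d^i=0$ for $i>(\rk U)^3$. Compare the expansions
\[
m^s=\sum_i\binom si m_d^i\,m'^{\,s-i},\qquad m_d\,m^{s-1}=\sum_i\frac is\binom si m_d^i\,m'^{\,s-i}.
\]
Lemma \ref{semi}(i) gives $\wt(d)\leq(\rk U)^3/s\to0$.

Next we write $c=c'+c''$, with $\nu(c')\to0$ and $\nu(c'')\to0$ for suitable distinguished indices. The operator $\mu_c$ acts on the first two indices. Let $\Pi$ be its spectral projector for the eigenvalues at least $\sqrt\delta$, and set $c'':=\Pi c$ and $c':=c-c''$. For $c'$ we distinguish the third index. Then $\rho_{c'}\leq\rho_c\leq\delta$ and $\mu_{c'}\leq\sqrt\delta$. For $c''$ we distinguish the first index. Then $\rho_{c''}=\tr_2(\Pi\mu_c)\leq\tr_2\mu_c\leq\delta$, where $\tr_2$ is the partial trace over the second index. To bound $\mu_{c''}$, let $\phi$ be a unit tensor in the last two indices, and let $\Pi_\phi$ be the projector onto $W\otimes\phi$. Since $R_{c''}=\Pi R_{c''}\Pi$ has trace at most one,
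\[
\tr(R_{c''}\Pi_\phi)\leq\|\Pi\,\Pi_\phi\Pi\|_{\rm op}=\|\Pi_\phi\Pi\,\Pi_\phi\|_{\rm op}\leq\|\tr_2\Pi\|_{\rm op}\leq\sqrt\delta .
\]
The second inequality follows from the singular value decomposition of $\phi$, and the third from $\sqrt\delta\,\Pi\leq\mu_c$. Hence $\mu_{c''}\leq\sqrt\delta$, as required.

Now expand $\sK$ by labelling the edges of the tetrahedron. By \eqref{tetra}, \eqref{small} and the last two paragraphs, every term with a vertex $a$, $c$ or $d$ tends to zero. In the three remaining terms the $W$ edges form a perfect matching, and each term equals $(T(b_U),T(b_U)^\times)$. We have $\|T(a_W)\|\to0$, so the first relation of Lemma \ref{rel}(i) gives
\[
\{\sK\}=3y+o(1).
\]
Also $(\Omega_{WW},\Omega_{WW})\geq-\delta$ by \eqref{signs}. When we substitute this and \eqref{Nbound} in $\{\Phi\}$, the terms in $y$ cancel:
\[
0\geq\{\Phi\}\geq1-18\,|\rho_{a_U}|^2-o(1).
\]
The operator $\rho_{a_U}$ has trace $(1-x)/3$. It commutes with the complex structure, so its eigenvalues have even multiplicity, and $|\rho_{a_U}|^2\leq(1-x)^2/18$. Therefore $x\to0$, two eigenvalues of $\rho_{a_U}$ tend to $1/6$, and the others tend to zero. The same is then true of the eigenvalues of $\rho$.

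\vskip4pt
\noindent{\it Step 3: a splitting of rank two.}
Replace $U$ by the top eigenspace of $\rho$, which has rank two and lies in the former $U$. Then \eqref{hyp} holds for a new $\delta$, and $d=0$. The new $\wt(b)$ is at most the former $x$, so it tends to zero. Since $\wt(a)+2\wt(b)=\tr\rho|_U\to1/3$, the new $x$ also tends to zero.

All error terms are now small compared with $x$. By Lemma \ref{est}, $y=O(x^2)$. By \eqref{blocks}, \eqref{small} and Lemmas \ref{rel}(ii) and \ref{est},
\[
(\Omega_{WW},\Omega_{WW})=O\big(\nu(a_W)\,x+x^2\big)=o(1)x .
\]
In a labelled tetrahedron, the number of vertices $a$ is even. The terms with four such vertices vanish by Lemma \ref{rel}(ii). By \eqref{tetra} and \eqref{small}, those with two are $o(1)x$, and those with none are $O(x^2)$. Thus $\{\sK\}=o(1)x$. Finally, $|\rho_{a_U}|^2=(1-x)^2/18$. From \eqref{Nbound} we get
\[
0\geq\{\Phi\}\geq1-(1-x)^2-o(1)x=(2-o(1))\,x .
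\]
So $x=0$ and $\{\Phi\}=0$ far enough along the sequence. These families are not counterexamples, a contradiction.
\end{proof}

Taking $r=0$ shows that $\Psi_s$ is nef, since $\lambda_g$ vanishes on subvarieties of $\Delta_{\rm irr}$. We may and do assume that $s_0\geq13$.

\section{The case of equality}
\label{equality}

Fix $s\geq s_0$. Consider a generically finite family with $\int\lambda_gh^rm^{s-2}\Phi=0$. Suppose that, at a general point, a general $v$ is regular and $m$ has rank at least $s$ on $T_v$. Lemma \ref{semi}(i) gives $\int\lambda_gh^rm^s>0$. We may then apply Proposition \ref{key}, followed by Lemma \ref{semi}(i) once more, to obtain:
\begin{equation}
\label{E}
\text{\it there is $U$ of rank two such that $k^\perp$ vanishes on $T_v$ for general $v$.}
\end{equation}
We now translate this condition into geometry.

\subsection{The rank of \texorpdfstring{$m$}{m}}
We use the adjoint forms of Collino and Pirola (\cite{CP}), with which Pirola and Zucconi characterized the hyperelliptic locus (\cite{PZ}). Let $C$ be smooth. A class $\xi\in H^1(T_C)$ defines a first-order deformation, with parameter $t$, and an extension $0\to\mathcal O_C\,dt\to\mathcal E\to K_C\to0$. If $v\in H^0(K_C)$ and $\xi v=0$, then $\tilde v$ is a holomorphic section of $\mathcal E$ lifting $v$. Among such lifts, it is the one with trace zero along a relative canonical divisor, because the values of $j$ on a canonical divisor add up to zero. If also $\xi v'=0$, write $\tilde v\wedge\tilde v'=dt\wedge[v,v']$ with $[v,v']\in H^0(K_C)$. By \eqref{defk},
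\begin{equation}
\label{adj}
k_\xi(v,v',\bar w)=\int_C[v,v']\wedge\bar w\qquad\text{for all } w\in H^0(K_C).
\end{equation}

\begin{lem}
\label{rank}
Let $C$ be smooth and not hyperelliptic, and let $\mathcal T\subset H^1(T_C)$ be a subspace of dimension at least $2g-2$. For general $v$, the map $\mathcal T\to H^{0,1}$, $\xi\mapsto\xi v$, is surjective, and $m$ has rank at least $g-3$ on its kernel.
\end{lem}

\begin{proof}
The annihilator of $\mathcal T$ gives a linear subspace of $\mathbb PH^0(2K_C)$ of dimension at most $g-2$. The multiplication map $|K_C|\times|K_C|\to|2K_C|$ is finite, so the preimage of this subspace does not dominate the first factor. This proves the surjectivity.

It remains to show that $N_v:=\{\xi\in H^1(T_C):\xi v=0,\ k_\xi=0\}$ has dimension at most one. Each $\xi\in N_v$ defines a symmetric form on $H^0(K_C)/\mathbb Cv$. The degenerate ones fill a subset of codimension at most one in $N_v$. For such a $\xi$, choose $v'$ independent of $v$ with $\xi v'=0$, and let $Z$ be the divisor of common zeros of $v$ and $v'$. By \eqref{adj}, $[v,v']=0$. So $\tilde v$ and $\tilde v'$ generate a lift of $K_C(-Z)$ to $\mathcal E$. This means that $\xi$ lies in the span of the Schiffer variations at the points of $Z$. By the general position theorem, $\deg Z\leq g-2$. There are finitely many possible $Z$. Hence there are $g-2$ zeros of $v$ whose Schiffer variations span a space meeting $N_v$ in dimension at least $\dim N_v-1$.

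In particular, $\dim N_v\leq g-1$. The space $\{\xi:\xi v=0\}$ has dimension $2g-3$, so the map $\xi\mapsto k_\xi$ has rank at least $g-2$. Since Schiffer variations span $H^1(T_C)$, this map is injective on the span of the Schiffer variations at $g-2$ general points. For general $v$, every choice of $g-2$ of its zeros is general. Therefore $\dim N_v-1\leq0$.
\end{proof}

\subsection{Recovering the double cover}

\begin{lem}
\label{cover}
Let $Y\to\MM_g$ be generically finite, with $\dim Y\geq2g-2$, $g\geq7$, and with general curve $C$ not hyperelliptic. Suppose that \eqref{E} holds. Let $v_0$ span $U^{1,0}$. Then:
\begin{enumerate}
\item[(i)] $v_0$ has simple zeros $p_1,\dots,p_{2g-2}$, and the Schiffer variations $\xi_i$ at these points lie in the sum of the spaces $T_v$, for $v$ in any dense open set;
\item[(ii)] the linear system $W^{1,0}$ maps $C$ with degree two onto an elliptic normal curve, with ramification points $p_i$.
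\end{enumerate}
\end{lem}

\begin{proof}
A general fibre of the local period map of $U$ has dimension at least $2g-3$. Along it, $v_0$ can be chosen with constant periods. Differentials with $z$ distinct zeros and fixed absolute periods depend on at most $z-1$ parameters, the relative periods. So the zeros of $v_0$ are simple. The tangent space to the fibre is the whole space $\{\xi:\xi v_0=0\}$, which is spanned by the $\xi_i$.

Let $\sum r_i\,{\rm ev}_{p_i}=0$ be a relation among the evaluations of $H^0(K_C)$ at the $p_i$. With suitable normalizations, $\xi_iv=v(p_i)\,{\rm ev}_{p_i}$, so $\sum r_i\xi_i/v(p_i)$ lies in $T_v$. If a linear form $\ell$ vanishes on the general $T_v$, then $\sum r_i\ell(\xi_i)/v(p_i)=0$ identically in $v$. The linear forms $v(p_i)$ are pairwise non-proportional, hence $r_i\ell(\xi_i)=0$ for all $i$. For each $i$ there is a relation with $r_i\neq0$, since $h^0(\mathcal O_C(p_i))=1$. This proves (i).

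Choose a coordinate $z$ at $p_i$ with $v_0=d(z^2)$. Normalize $\xi_i$ as the deformation which is trivial away from $p_i$, and is glued to a disc with coordinate $z_t$ by $z^2=z_t^2+t$. Let $v$ vanish at $p_i$. Its constant extension is holomorphic modulo $t^2$, since $z^l=z_t^l+\frac l2tz_t^{l-2}$ for $l\geq2$. The trace of this extension along the relative divisor of $v_0$ is $(v/v_0)(p_i)\,dt$. Therefore
\begin{equation}
\label{lift}
\tilde v=v-\frac{(v/v_0)(p_i)}{2g-2}\,dt,\qquad\text{and}\qquad[v_0,v]=\frac{(v/v_0)(p_i)\,v_0-v}{2g-2}.
\end{equation}
By (i) and \eqref{E}, $k_{\xi_i}(v_0,v,\bar v_0)=0$ for $v\in W^{1,0}$. By \eqref{adj} and \eqref{lift}, every $v\in W^{1,0}$ vanishing at $p_i$ vanishes there twice. As $K_C$ is very ample, $p_i$ is not a base point of $W^{1,0}$. So the map $C\to\mathbb P^{g-2}$ defined by $W^{1,0}$ is ramified at all the $p_i$.

If this map were birational, its image would have arithmetic genus at least $3g-2$. But the image has degree at most $2g-2$, and Castelnuovo's bound is $g+3$. Since the image has degree at least $g-2$, the map has degree two, onto a curve of degree at most $g-1$. That curve is not rational, so it is an elliptic normal curve.
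\end{proof}

\begin{proof}[Proof of Theorem \ref{nef}]
We have seen that $\Psi_s$ is nef. If its degree on $X$ is zero, then Lemmas \ref{rank} and \ref{cover} give $X=\BB_g$. Conversely, on a family covering $\BB_g$, let $U$ and $W$ be the invariant and anti-invariant parts of $\HH$ for the bielliptic involution. The form $k$ is invariant, so $k^\perp=0$, and Lemma \ref{rel}(iii) applies.
\end{proof}

\subsection{Curves with an elliptic tail}
Consider the glueing map $\BM_{g,1}\times\BM_{1,1}\to\BM_{g+1}$, and pull back $\Psi_s$ and $h$ by it.

\begin{lem}
\label{tail}
Let $g\geq s+3$, and let $X\subset\BM_{g,1}\times\BM_{1,1}$ be a subvariety dominating $\BM_{1,1}$. Suppose that in its general element $(C,p,E)$ the curve $C$ is smooth and not hyperelliptic, and that for fixed general $E$ the curve $C$ depends on at least $2g-2$ moduli. Then $\Psi_sh^r\cdot[X]=0$, where $r=\dim X-g-1-s$, if and only if $X=\BB_{g,1}\times\BM_{1,1}$.
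\end{lem}

\begin{proof}
The curves in $\BB_{g,1}\times\BM_{1,1}$ have an involution, equal to $-1$ on $E$, whose invariant cohomology has rank two. So the degree is zero by Lemma \ref{rel}(iii).

For the converse, set $\zeta(\gamma):=p^*\tilde\gamma$ for $\gamma\in H^1(C)$. On the glued curve, the lift of $\gamma$ is $\tilde\gamma-\frac1g\zeta(\gamma)$ on $C$ and $\frac{g-1}g\zeta(\gamma)$ on $E$. Hence
\begin{equation}
\label{glue}
k_{C\cup E}=k_C+\tfrac1g\big((g-1)\,\omega_E-\omega_C\big)\wedge\zeta .
\end{equation}
Apply Lemma \ref{rank} to the deformations of $C$ in $X$ with $E$ fixed. Since $E$ varies, a general $v\in H^{1,0}(C\cup E)$ is regular. By \eqref{glue}, $m$ has rank at least $g-3$ on $T_v$. Thus \eqref{E} holds for the glued curves.

By Lemma \ref{semi}(iii), either $U=H^1(E)$ or $U\subset H^1(C)$. In the first case \eqref{glue} has no component in $U\wedge\Lambda^2W$, so $m$ vanishes on $T_v$, which is absurd. Hence $U\subset H^1(C)$. By \eqref{glue}, on $T_v$ we have $\zeta(\gamma)=0$ for $\gamma\in W\cap H^1(C)$, and $k_C^\perp=0$. A motion of $p$ with $C$ and $E$ fixed would lie in $T_v$ and violate the first condition. So a general fibre of $X$ over $\BM_{1,1}$ is generically finite over its image in $\BM_g$, and Lemma \ref{cover} applies to it. The curve $C$ is bielliptic, and $\zeta(v)(\xi_i)=0$ for all $i$ and all anti-invariant $v\in H^0(K_C)$.

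Suppose that $p$ is not a ramification point. Let $\dot p_i$ be its velocity in the deformation $\xi_i$, which is trivialized away from $p_i$. There is an anti-invariant $v$ vanishing twice at $p_i$ with $v(p)\neq0$. By \eqref{lift}, $v(\dot p_i)=\zeta(v)(\xi_i)=0$, so $\dot p_i=0$. Using \eqref{lift} again, $\zeta(v_0)(\xi_i)=-1/(2g-2)$ for all $i$. On the other hand, up to a common factor, $\xi_i$ pairs with a quadratic differential $q$ as ${\rm Res}_{p_i}(q/v_0)$. Thus $\sum_i\xi_i=0$ by the residue theorem, a contradiction.
\end{proof}

\section{A test cycle}
\label{test}

Theorem \ref{nef} does not constrain boundary or hyperelliptic cycles enough for our purpose. For these we use the glueing construction of Graber and Pandharipande and of van Zelm (\cite{GP}, \cite{vZ}), together with the holomorphic forms used by Arena et al.\ (\cite{Ar}). In even genus, the statement below for $\BB_g$ and for boundary cycles is essentially in \cite{Ar}. In odd genus we insert an elliptic bridge.

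Let $g\geq17$, and let $e$ be the odd number among $g-1$ and $g-2$. Let $\varepsilon$ be the cycle on $\BM_{1,e}\times\BM_{1,e}$ given by the alternating projector of the symmetric group. The alternating part of $H^*(\BM_{1,e})$ is the Hodge structure of cusp forms of weight $e+1$ (\cite{CF}). It is nonzero, and has types $(e,0)$ and $(0,e)$. Hence $\varepsilon$ has nonzero degree on the diagonal. Moreover, $\varepsilon$ pulls back to zero on any smooth projective variety that fails to dominate one of the two factors. In particular, it is annihilated by the $\psi$ classes of the factors.

If $g$ is even, let $\Gamma$ be a point, and glue the two curves along their $e$ marked points. If $g$ is odd, fix an elliptic curve $E_0$ and let $\Gamma:=E_0$. For $y\in\Gamma$, glue the first $e-1$ pairs of points, and join the last pair through the stable model of $(E_0,0,y)$. In both cases we obtain a map
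\[
\iota\colon Q:=\BM_{1,e}\times\BM_{1,e}\times\Gamma\to\BM_g,
\]
and a cycle $\eta:=\iota_*(\varepsilon\times\Gamma)$ of dimension $g-1$.

\begin{lem}
\label{forms}
Let $\phi\colon\BM_{1,e}\to\BM_{2,e}$ attach a fixed smooth two-pointed elliptic curve at the last marked point. Then $\phi^*$ is zero on $H^{e,0}$ and on $H^{0,e}$.
\end{lem}

\begin{proof}
A holomorphic $e$-form on $\BM_{2,e}$ gives a closed holomorphic form on the $e$-th fibre power of the universal curve over $\MM_2$. Let $l$ be the lowest degree in the base directions among its terms. The leading term is a sum of $l$-forms $\beta$ on $\MM_2$ with values in copies of $\EE^{\otimes(e-l)}$. Since the form is closed, each $\beta$ is annihilated by the period derivative, acting on any one tensor factor. The tangent space of $\MM_2$ is ${\rm Sym}^2\EE^\vee$. For $x,x'\in\EE^\vee$, the condition reads
\[
x\otimes\iota_x\beta=0\quad\text{if } l=0,\qquad x\otimes\iota_x\beta(x'^2)=x'\otimes\iota_{x'}\beta(x^2)\quad\text{if } l=1,
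\]
where $\iota_x$ contracts the first factor. Either condition forces $\beta=0$. So $l\geq2$, and the form vanishes on tangent vectors whose images in the base span at most a line. By continuity, this holds wherever $\BM_{2,e}\to\BM_2$ is smooth. The general point of the image of $\phi$ is such a point, and this image lies over a curve in $\BM_2$.
\end{proof}

\begin{prop}
\label{eta}
One has $\eta\cdot[\BB_g]\neq0$. Let $X$ be a subvariety of dimension $2g-2$ whose general element is singular or hyperelliptic. If $\eta\cdot[X]\neq0$, then $g$ is odd and the general element of $X$ is a smooth non-hyperelliptic curve with a smooth elliptic tail. Moreover, some element of $X$ has tail $E_0$.
\end{prop}

\begin{proof}
Let $Q^\circ\subset Q$ be the open set where both $e$-pointed curves are smooth, and have no nontrivial automorphism preserving the set of marked points. The cycle $\varepsilon\times\Gamma$ annihilates cycles outside $Q^\circ$, so it is enough to compute pull-backs to $Q^\circ$.

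A limit of nontrivial involutions of smooth curves is not the identity on any component. On a curve in $\iota(Q^\circ)$, such a limit must therefore exchange the two $e$-pointed components. The quotient then has genus at least one. Its genus is one exactly when the involution respects the order of the marked points, and has rational quotient on the bridge, if there is one. Such an involution exists only over the diagonal. There it is unique, and it is smoothable.

Consequently, near these points $\BB_g$ is the fixed locus of the involution in the deformation space. Its normal bundle is the anti-invariant part of the tangent bundle, and its preimage in $Q^\circ$ is the reduced diagonal times $\Gamma$. For even $g$, this has the expected codimension. For odd $g$, there is an excess line bundle, spanned by the anti-invariant combination of the smoothing parameters of the two nodes at the ends of the bridge. Its class is $-\psi-\psi'$, where $\psi$ comes from $\BM_{1,e}$ and $\psi'$ has degree one on $\Gamma$. In both cases, $\eta\cdot[\BB_g]$ is a nonzero multiple of the degree of $\varepsilon$ on the diagonal.

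Suppose that $X\subset\Delta_{\rm irr}$, so that $[X]$ is the push-forward of a class on $\BM_{g-1,2}$. By the excess intersection formula, its pull-back to $Q^\circ$ is a sum over the glueing nodes. Each term is the product of $-\psi-\psi'$, for the two branches of the node, with a class pulled back from $\BM_{g-1,2}$ by normalizing that node. Only the $\psi$ class on the bridge can survive multiplication by $\varepsilon$. It fixes a point of $\Gamma$. The map to $\BM_{g-1,2}$ then factors through $\phi$ on one of the two factors, and the term is zero by Lemma \ref{forms}.

Finally, $\eta\cdot[X]=0$ if $X$ misses $\iota(Q^\circ)$. A curve in $\iota(Q^\circ)$ has no separating node, except when $g$ is odd and $y=0$. It then has just one, which cuts off the tail $E_0$. By the discussion above, these curves are not limits of hyperelliptic curves, and this remains true after removing the tail. The statement follows.
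\end{proof}

\section{Loci of ramification points on bielliptic curves}
\label{loci}

We prove Theorem \ref{main} with $g_0:=s_0+4$, using the class $\Psi:=\Psi_{s_0}$. Let $Z$ be an effective cycle numerically equivalent to $\BB_{g,n}$. It is enough to show that $\BB_{g,n}$ appears in $Z$ with coefficient one. The rest of $Z$ is then effective and numerically trivial, hence zero.

\subsection{The case \texorpdfstring{$n=0$}{n=0}}
The class $\Psi h^{g-2-s_0}$ is nef and has degree zero on $\BB_g$. It thus has degree zero on every component $X$ of $Z$. By Theorem \ref{nef}, either $X=\BB_g$, or the general element of $X$ is singular or hyperelliptic.

We claim that $\eta\cdot[X]=0$ in the second case, provided that $E_0$ is general. Otherwise, by Proposition \ref{eta}, $X$ comes from a subvariety of $\BM_{g-1,1}\times\BM_{1,1}$ that dominates $\BM_{1,1}$, with general curve $C$ smooth and not hyperelliptic. For a fixed tail, $C$ depends on at least $2g-4$ moduli. Lemma \ref{tail} in genus $g-1$ then gives $\dim X=2g-3$, which is false.

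Since $\eta\cdot Z=\eta\cdot[\BB_g]\neq0$, the coefficient of $\BB_g$ in $Z$ is one.

\subsection{The case \texorpdfstring{$n=1$}{n=1}}
By the case $n=0$, every component $X$ of $Z$ that is not contracted by the map to $\BM_g$ has image $\BB_g$. The nef class of Lemma \ref{tail} has degree zero on $Z\times\BM_{1,1}$, hence on $X\times\BM_{1,1}$. By the same lemma, $X=\BB_{g,1}$. Comparing push-forwards to $\BM_g$ shows that its coefficient is one.

\subsection{The case \texorpdfstring{$n=2$}{n=2}}
Let $\pi_1,\pi_2\colon\BM_{g,2}\to\BM_{g,1}$ be the forgetful maps. Suppose that a component $X$ of $Z$ is not contracted by one of them. By the case $n=1$, its image is $\BB_{g,1}$. It is then generically finite over $\BB_g$, so it is not contracted by the other map either. Hence either $X=\BB_{g,2}$, or both marked points lie on a rational tail attached at a ramification point.

Let $\theta$ be the pull-back to $\MM_{g,2}^{ct}$, by $j(p_1)-j(p_2)$, of the non-negative $(1,1)$-form that $\omega$ defines on the universal Jacobian. Like $m$, it is a multiple of the curvature of a biextension metric (\cite{Ha}), so it is algebraic and semipositive. Consider the class $\lambda_gh^{g-3}\theta$, with $h$ pulled back from $\BM_g$.

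This class has degree zero on the locus with a rational tail, where $\theta=0$. It also has degree zero on any $X$ contracted by both $\pi_1$ and $\pi_2$. Indeed, $\lambda_gh^{g-3}\cdot[X]$ is zero unless the image of $X$ in $\BM_g$ has dimension $2g-3$ and meets $\MM_g^{ct}$. In that case it is a multiple of a general fibre. The components of this fibre are contracted by $\pi_1$ and $\pi_2$, so $j(p_1)$ and $j(p_2)$ are constant on them.

On $\BB_{g,2}$, the one-form $p_1^*\tilde v_0-p_2^*\tilde v_0$ takes the value $1$ on the Schiffer variation $\xi_1$. By Lemma \ref{cover}(i), $\theta$ is therefore nonzero on $T_v$ for some regular $v$. By Lemma \ref{semi}(i), the class has positive degree on $\BB_{g,2}$. So the coefficient of $\BB_{g,2}$ in $Z$ is one.

\subsection{The case \texorpdfstring{$n\geq3$}{n>2}}
Here we forget marked points, as in the recursion of \cite{CT}. Let $X$ be a component of $Z$ that is not contracted by the map to $\BM_g$. By the case $n=2$, each of its images in $\BM_{g,2}$ is $\BB_{g,2}$. Thus its general element has $n$ distinct marked ramification points, and $X=\BB_{g,n}$. Pushing forward to $\BM_g$ shows that its coefficient is one.

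\vskip4pt

It remains to prove the last assertion of Theorem \ref{main}. The pull-back of a tautological class by a glueing map has a tautological K\"unneth decomposition (\cite{GP}), which involves only classes of even degree. Hence $\eta$ annihilates tautological classes. Forgetful push-forwards preserve tautological classes, and they send $[\BB_{g,n}]$ to a positive multiple of $[\BB_g]$. By Proposition \ref{eta}, $[\BB_{g,n}]$ is not numerically equivalent to a tautological class. \qed

\begin{rem}
Some lower bound on $g$ is necessary, since the bielliptic divisor in $\BM_2$ is equivalent to an effective boundary divisor. It would be interesting to find the least possible $g_0$, and to decide whether $[\BB_g]$ remains extremal in the closure of the effective cone.
\end{rem}

\end{document}
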